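\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Teo}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{Lem}{Lemma}
\newtheorem{Def}{Definition}
\theoremstyle{remark}
\newtheorem{Rem}{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\varepsilon}
\newcommand{\I}{\mathcal I}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[Newton equations that are integrable at infinity]{Periodic Newton equations that are totally integrable at infinity are dense}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the equation $\ddot x=-V_x(x,t)$, with $V$ periodic in both variables, at large velocities. If $V$ is a travelling wave, a neighbourhood of infinity in phase space is foliated by invariant tori. Bialy asked whether any other potential has this property, which is the analogue of the Birkhoff conjecture for these equations. We prove that the potentials with this property are dense in $C^\infty(\T^2)$. The proof starts from the formal expansion of the invariant tori at infinity, and turns it into a true foliation by a small change of the potential. For the resulting potentials the expansion of Mather's $\beta$-function converges, and we compute its first coefficients. We illustrate the results with travelling waves and with a forced pendulum, for which integrability at infinity coexists with chaos at bounded velocities.
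\end{abstract}

\section{Introduction}

Near the boundary of a convex billiard table, the caustics and Mather's $\beta$-function have formal expansions to all orders. Sorrentino \cite{Sor}, building on \cite{Amiran, MM}, computed them by writing the invariance condition as a power series in a parameter that vanishes on the boundary. Here we carry this idea over to a particle in a periodic field, where infinite velocity plays the part of the boundary, and we use it to construct integrable systems.

Let $\T=\R/\Z$ and $V\in C^\infty(\T^2)$. The \emph{Newton equation} with potential $V$ is
\begin{equation}\label{newton}
\dot x=p,\qquad \dot p=-V_x(x,t).
\end{equation}
It defines a flow on $\T^2\times\R\ni(x,t,p)$, which does not change if a function of $t$ is added to $V$. The graph $\{p=P(x,t)\}$ of a smooth function is invariant exactly when $P_t+PP_x+V_x=0$. We write $\av{\cdot}$ for the average over $\T^2$.

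\medskip
\noindent{\bf 1.1 - Total integrability.}

The equation is \emph{totally integrable} on a region of phase space if that region is foliated by invariant graphs. On the whole phase space this happens only when $V$ does not depend on $x$. This is a form of Hopf rigidity; see \cite{BP, Problems}. We are concerned with a local version.

\begin{Def}
The potential $V$ is \emph{totally integrable at infinity} if \eqref{newton} is totally integrable on a region that contains $\{|p|\ge c\}$ for some $c$.
\end{Def}

For every smooth $V$, KAM theory gives a Cantor family of invariant graphs accumulating at $p=\pm\infty$ \cite{Levi}, just as Lazutkin's caustics accumulate at the boundary of a table \cite{Laz}. The definition asks that this family have no gaps.

The known examples are the \emph{travelling waves}
\begin{equation}\label{wave}
V(x,t)=v(mx+kt)+v_1(t),\qquad m,k\in\Z,\quad m\neq0,
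\end{equation}
with first integral $\frac12(p+k/m)^2+v(mx+kt)$. The search for other examples has concentrated on integrals that are polynomial in $p$, and in low degree it leads back to travelling waves; see \cite{Bialy}.

\medskip
\noindent{\bf 1.2 - The analogue of the Birkhoff conjecture.}

The Birkhoff conjecture says that only ellipses have a foliation by caustics near the boundary. We refer to \cite{BM} for a survey; a proof for smooth tables of positive curvature has been announced in \cite{OA}. The corresponding problem for \eqref{newton} is Question 3 of Bialy's contribution to the problem list \cite{Problems}.

\medskip
\noindent{\bf Question (Bialy).} \emph{Is there a potential, other than a travelling wave, that is totally integrable at infinity?}

\medskip
\noindent{\bf 1.3 - Mather's $\beta$-function.}

Let $L=\frac12\dot x^2-V(x,t)$. The \emph{$\beta$-function} assigns to $\omega\in\R$ the least mean action of a curve with mean velocity $\omega$; see \cite{Mather}. Suppose that $S=cx-Et+(\text{a function on }\T^2)$ solves the Hamilton--Jacobi equation
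\begin{equation}\label{HJ}
S_t+\tfrac12S_x^2+V=0 .
\end{equation}
Then $\{p=S_x\}$ is invariant, and $L-\frac{d}{dt}S=\frac12(\dot x-S_x)^2$ along any curve. So if the orbits on this graph have mean velocity $\omega$, then
\begin{equation}\label{betaS}
\beta(\omega)=c\,\omega-E .
\end{equation}

\medskip
\noindent{\bf 1.4 - Main results.}

The answer to Bialy's question is yes, and such potentials can be found near any given one.

\begin{Teo}\label{main}
Let $V_0\in C^\infty(\T^2)$ and let $j,K$ be positive integers. For every sufficiently small $r>0$ there are $V\in C^\infty(\T^2)$ and $Q\in C^\infty(\T^2\times[-r,r])$ such that:
\begin{itemize}
\item $\|V-V_0\|_{C^j}\le r^K$;
\item the graphs
$$\Gamma_\e=\{p=\e^{-1}+\e\,Q(x,t,\e)\},\qquad 0<|\e|\le r,$$
are invariant for \eqref{newton}, and they smoothly foliate a region containing $\{|p|\ge 2/r\}$;
\item on each $\Gamma_\e$ the flow is smoothly conjugate to a linear flow.
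\end{itemize}
In particular, the potentials that are totally integrable at infinity are dense in $C^\infty(\T^2)$.
\end{Teo}

These potentials are obtained as smooth functions, but their foliations are analytic in $1/p$. To state this, let $\tilde V=V-\int_0^1V\,dx$, let $U$ be the function with $U_x=\tilde V_t$ and $\int_0^1U\,dx=0$, and put
$$
\I_2=\av{\tilde V^2},\qquad \I_3=\av{\tilde VU},\qquad \I_4=\av{3U^2+\tilde V^3}.
$$

\begin{Teo}\label{analytic}
The potentials $V$ constructed in Theorem \ref{main} have the following properties.
\begin{itemize}
\item There is a first integral
$$F=p+\sum_{n\ge0}A_n(x,t)\,p^{-n-1},\qquad A_n\in C^\infty(\T^2),\quad A_0=\tilde V,$$
where the series converges uniformly for large $|p|$.
\item For large $|\omega|$, the $\beta$-function is the sum of a convergent series $\frac12\omega^2+\sum_{n\ge0}\beta_n\omega^{-n}$, with
$$
\beta_0=-\av V,\quad\beta_1=0,\quad\beta_2=-\tfrac12\I_2,\quad\beta_3=\I_3,\quad\beta_4=-\tfrac12\I_4 .
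$$
\end{itemize}
\end{Teo}

\begin{Cor}\label{benney}
Benney's moment chain \cite{Benney},
$$\partial_tA_n+\partial_xA_{n+1}+nA_{n-1}\,\partial_xA_0=0\qquad(n\ge0),$$
has smooth doubly periodic solutions with $|A_n|\le C^{n+1}$. The function $A_0$ can be taken arbitrarily $C^\infty$-close to any smooth function on $\T^2$ with zero mean in $x$.
\end{Cor}

\begin{Rem}
The contrast with billiards comes from a count of parameters. A foliation imposes one condition for each resonant frequency $(m,k)\in\Z^2$ in a cone. A table is described by a function of one variable, while a potential has a Fourier coefficient for every $(m,k)$. The difficulty is that a potential cannot be localized in $p$: each correction acts on all the tori at once.
\end{Rem}

\begin{Rem}
The closest earlier work known to us is a preprint of Corsi and Kaloshin \cite{CK}. It concerns non-Liouville metrics on $\T^2$, close to a flat one, that are integrable on part of the phase space. The idea of spending a cone of Fourier modes to cancel resonances comes from there, although we use none of its results. Constructing integrable systems by inverting a Radon-type transform within a Nash--Moser scheme goes back to Guillemin \cite{Gui}; see also \cite{ABB}. The iteration with an approximate inverse follows Zehnder \cite{Zeh}. Complex rotation numbers, which we use for Theorem \ref{analytic}, are a classical device; see \cite{CMS}.
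\end{Rem}

\begin{Rem}
Our construction uses cut-off functions. It does not decide whether such a $V$, other than \eqref{wave}, can be real analytic.
\end{Rem}

Section \ref{proof} contains the proofs. Section \ref{examples} discusses travelling waves and a forced pendulum.

\section{Proof of Theorem \ref{main}}\label{proof}

Subtracting $\int_0^1V_0\,dx$ now and adding it back at the end, we may assume that $V_0$ has zero mean in $x$. The proof has five steps:
\begin{itemize}
\item[\S\ref{s1} -] write \eqref{HJ} in a form that is regular at infinity, and solve it formally;
\item[\S\ref{s2} -] find an angle variable that straightens the linearized equation;
\item[\S\ref{s3} -] solve the linearized equation, using the potential to remove all resonances;
\item[\S\ref{s4} -] run a Newton iteration starting from the formal solution;
\item[\S\ref{s5} -] deduce the foliation.
\end{itemize}
Theorem \ref{analytic} and Corollary \ref{benney} are proved in \S\ref{s6}.

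\subsection{The formal expansion at infinity}\label{s1}

We look for solutions of \eqref{HJ} of the form
\begin{equation}\label{ansatz}
S=-\frac{t}{2\e^2}+\frac x\e+\e\big(w(x,t,\e)-\kappa(\e)\,x\big),
\end{equation}
with $w$ periodic in $(x,t)$. Put $Q=w_x-\kappa$. Then $S_x=\e^{-1}+\e Q$, and the left-hand side of \eqref{HJ} equals
\begin{equation}\label{Phi}
\Phi(w,\kappa,V):=Q+\e w_t+\tfrac12\e^2Q^2+V .
\end{equation}
This expression is regular at $\e=0$.

\begin{Lem}\label{formal}
Let $V$ be smooth, with zero mean in $x$. Then $\Phi=0$ has a formal solution $w=\sum w_n\e^n$, $\kappa=\sum\kappa_n\e^n$ with $w_n\in C^\infty(\T^2)$. It is unique up to adding constants to the $w_n$, and
\begin{equation}\label{kappa}
\kappa=\tfrac12\I_2\,\e^2-\I_3\,\e^3+\tfrac12\I_4\,\e^4+\dots
\end{equation}
\end{Lem}

\begin{proof}
With $Q_n=\partial_xw_n-\kappa_n$, the equations are
$$
Q_0=-V,\qquad Q_n=-\partial_tw_{n-1}-\frac12\sum_{i+l=n-2}Q_iQ_l\quad(n\ge1).
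$$
Suppose that $Q_0,\dots,Q_{n-1}$ are known and that their means in $x$ do not depend on $t$. Then $Q_{n-1}$ determines $\kappa_{n-1}$, and it determines $w_{n-1}$ up to a periodic function of $t$. There is a choice of that function, unique up to a constant, for which the mean of $Q_n$ in $x$ does not depend on $t$. This continues the induction.

The first steps give $Q_1=U$ and $Q_2=-\partial_t\partial_x^{-1}U-\frac12V^2+(\text{a function of }t)$. The operator $\partial_t\partial_x^{-1}$ is symmetric on functions with zero mean in $x$, so $\av{Q_0Q_2}=\av{U^2}+\frac12\av{V^3}$. Averaging \eqref{Phi} gives $\kappa=\frac12\e^2\av{Q^2}$, and \eqref{kappa} follows.
\end{proof}

\subsection{The angle variable}\label{s2}

From now on the potential is one of the unknowns. Write $z=(w,\kappa,V)$, where $V$ does not depend on $\e$, and put $g=1+\e^2Q$. For an increment $\hat z=(\hat w,\hat\kappa,\hat V)$ we have
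\begin{align}
\Phi'(z)\hat z&=g\,(\hat w_x-\hat\kappa)+\e\hat w_t+\hat V,\label{lin}\\
\Phi(z+\hat z)&=\Phi(z)+\Phi'(z)\hat z+\tfrac12\e^2(\hat w_x-\hat\kappa)^2.\label{quad}
\end{align}
Define
$$
\vartheta=\e^3\partial_\e(\e w),\qquad \nu=\e+\e^3\partial_\e(\e\kappa),
$$
so that $\e^3\partial_\e S=t+\vartheta-\nu x$. Differentiating $S_t+\frac12S_x^2+V=\Phi$ in $\e$ and multiplying by $\e^4$, we get
\begin{equation}\label{angle}
(g\,\partial_x+\e\,\partial_t)(t+\vartheta-\nu x)=\e^4\,\partial_\e\Phi .
\end{equation}
Suppose that $1+\vartheta_t>0$, and use $y=t+\vartheta$ as a coordinate in place of $t$. If $\hat w(x,t)=W(x,y)$, then \eqref{angle} gives
\begin{equation}\label{straight}
g\,\hat w_x+\e\,\hat w_t=g\,(W_x+\nu W_y)+\e^4\,\partial_\e\Phi\;\frac{\hat w_t}{1+\vartheta_t}.
\end{equation}

\subsection{Removing the resonances}\label{s3}

Fix $0<r\le\frac12$ and write $\e=r\sigma$ with $\sigma\in[-1,1]$. We denote by $|\cdot|_j$ the $C^j$ norm in the variables $(x,t,\sigma)$, or in those of them on which a function depends. We use the following standard facts; see \cite[Appendix]{Hor} and \cite{Seeley}. Their constants do not depend on $r$.
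\begin{itemize}
\item[(T1)] $|uv|_j\le C_j(|u|_j|v|_0+|u|_0|v|_j)$, and $|u|_i\le C_j|u|_0^{1-i/j}|u|_j^{i/j}$ for $i\le j$. If $|u|_0\le\frac12$, then $|(1+u)^{-1}-1|_j\le C_j|u|_j$.
\item[(T2)] If $|h|_1$ is small, then $\mathrm{id}+h$ is a diffeomorphism and
$$|u\circ(\mathrm{id}+h)^{\pm1}|_j\le C_j(|u|_j+|h|_j|u|_1).$$
\item[(T3)] There is a linear extension operator from $\sigma\in[-1,1]$ to $\sigma\in\R$ that is bounded in every norm $|\cdot|_j$ and produces functions supported in $|\sigma|<2$.
\item[(T4)] There are smoothing operators $\mathcal S_\lambda$, $\lambda\ge1$, such that for $i\le j$
$$|\mathcal S_\lambda u|_j\le C_j\lambda^{j-i}|u|_i,\qquad |u-\mathcal S_\lambda u|_i\le C_j\lambda^{i-j}|u|_j .$$
\end{itemize}

\begin{Lem}\label{inverse}
For every $M$ there are $r_0>0$ and constants $C_j$ with the following property. Let $r\le r_0$, and let $z$ and $f(x,t,\sigma)$ be smooth and real, with $|z|_{11}\le M$. Then there is a smooth real $\hat z$ such that
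\begin{align}
|\hat z|_j&\le C_j\,r^{-1}\big(|f|_{j+11}+|z|_{j+11}|f|_{11}\big)\qquad(j\ge0),\label{tame}\\
|\Phi'(z)\hat z-f|_0&\le C_0\,|\Phi(z)|_1\,|\hat z|_1 .\label{approx}
\end{align}
\end{Lem}

\begin{proof}
Put $Z_j=1+|z|_j$ and $e(s)=e^{2\pi is}$. All constants below depend only on $M$ and $j$.

\smallskip
\emph{(a) Coordinates.} Let $\zeta=\nu/r$. Since $\partial_\e(\e w)=\partial_\sigma(\sigma w)$, and likewise for $\kappa$,
\begin{equation}\label{small}
|\vartheta|_j\le C_jr^3Z_{j+1},\qquad |\zeta-\sigma|_j+|g-1|_j\le C_jr^2Z_{j+1}.
\end{equation}
Extend $\vartheta$, $\zeta-\sigma$, $g-1$ and $f$ by (T3). For small $r$, the map
$$\Psi(x,t,\sigma)=(x,\,t+\vartheta,\,\zeta)=(x,y,\zeta)$$
is a diffeomorphism of $\T^2\times\R$, equal to the identity for $|\sigma|\ge2$. Write $u^\sharp=u\circ\Psi^{-1}$. By (T1) and (T2),
\begin{equation}\label{sharp}
|(u/g)^\sharp|_j\le C_j\big(|u|_j+Z_{j+1}|u|_1\big).
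\end{equation}
We shall find $\hat V(x,t)$, $W(x,y,\zeta)$ and $\chi(\zeta)$ such that
\begin{equation}\label{cohom}
W_x+r\zeta\,W_y-\chi=R:=\big((f-\hat V)/g\big)^\sharp\qquad\text{for }|\zeta|\le2 .
\end{equation}
We then take $\hat w=W\circ\Psi$ and $\hat\kappa=\chi\circ\zeta$. By \eqref{lin} and \eqref{straight}, on $|\sigma|\le1$ we have
$$\Phi'(z)\hat z-f=\e^3\sigma\,\partial_\sigma\Phi\;\frac{\hat w_t}{1+\vartheta_t},$$
which gives \eqref{approx}.

\smallskip
\emph{(b) The resonance conditions.} For $\xi=(m,k)\in\Z^2$, let $R_\xi(\zeta)$ be the Fourier coefficient of $R$ in $(x,y)$. The divisor in \eqref{cohom} is $m+rk\zeta$. Put
$$
\Lambda=\{(m,k)\in\Z^2:\ k\neq0,\ |m|\le3r|k|\},\qquad \zeta_\xi=-\frac m{rk}\in[-3,3]\quad(\xi\in\Lambda).
$$
We want $R_\xi(\zeta_\xi)=0$ for every $\xi\in\Lambda$. Let $\sigma_\xi$ be defined by $\zeta(\sigma_\xi)=\zeta_\xi$. With $X=(x,t)$, set
$$
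b_\xi=\frac{1+\vartheta_t}{g}\Big|_{\sigma=\sigma_\xi},\qquad \psi_\xi=k\,\vartheta|_{\sigma=\sigma_\xi},\qquad E_\xi(X)=b_\xi\,e(\xi\cdot X+\psi_\xi).
$$
Let $f_\xi$ be the $\xi$-th Fourier coefficient of $(f/g)^\sharp$ at $\zeta=\zeta_\xi$. Changing variables from $y$ back to $t$, we see that the conditions are
\begin{equation}\label{moment}
\av{\hat V\,\overline{E_\xi}}=f_\xi\qquad(\xi\in\Lambda).
\end{equation}

\smallskip
\emph{(c) The functions $E_\xi$ are almost orthonormal.} Let $H_{\xi\eta}=\av{E_\eta\overline{E_\xi}}-\delta_{\xi\eta}$. We claim that
\begin{equation}\label{gram}
|H_{\xi\eta}|\le C_j\,r^2Z_{j+3}\,(1+|\eta-\xi|)^{-j}\qquad(j\ge0).
\end{equation}
For $\xi=\eta$ this follows from \eqref{small}. For $d=\eta-\xi\neq0$ we first show that
\begin{equation}\label{lip}
|\psi_\eta-\psi_\xi|_j\le C_j\,r^2Z_{j+2}\,|d| .
\end{equation}
Regard $\vartheta$ as a function of $(X,\zeta)$. Then $\psi_\xi=k\,\vartheta(X,-m/(rk))$ makes sense for real $(m,k)$, with partial derivatives $-\vartheta_\zeta/r$ and $\vartheta-\zeta\vartheta_\zeta$. For $|\zeta|\le3$, their $C^j$ norms in $X$ are at most $C_jr^2Z_{j+2}$. Each half of the cone $|m|\le3r|k|$ is convex, so \eqref{lip} holds when $\xi$ and $\eta$ lie in the same half. Otherwise their second components $k,k'$ satisfy $|k|+|k'|\le|d|$, and \eqref{lip} follows directly from \eqref{small}.

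Now put $\varphi=(\psi_\eta-\psi_\xi)/|d|$. By \eqref{lip}, the map $X'=X+\varphi(X)\,d/|d|$ is a diffeomorphism of $\T^2$ for small $r$, and it satisfies
$$d\cdot X'=d\cdot X+\psi_\eta-\psi_\xi .$$
Hence $H_{\xi\eta}=\int_{\T^2}B(X')\,e(d\cdot X')\,dX'$, where $B$ is $b_\xi b_\eta$ divided by the Jacobian and written in the variable $X'$. By (T1), (T2), \eqref{small} and \eqref{lip}, we have $|B-1|_j\le C_jr^2Z_{j+3}$. Since $d\ne0$, we may replace $B$ by $B-1$ in the integral. The decay of Fourier coefficients then gives \eqref{gram}.

\smallskip
\emph{(d) Choice of the potential.} For sequences on $\Lambda$ let $\|v\|_j=\sum|\xi|^j|v_\xi|$. By \eqref{gram}, used with $j+3$,
$$
h_j:=\sum_{d\in\Z^2}(1+|d|)^j\sup_{\eta-\xi=d}|H_{\xi\eta}|\le C_jr^2Z_{j+6}.
$$
Choose $r_0$ so that $h_0\le\frac14$. The inequality $|\xi|^j\le2|\eta|^j+C_j|\xi-\eta|^j$ gives
$$
\|Hv\|_0\le\tfrac14\|v\|_0,\qquad\|Hv\|_j\le\tfrac12\|v\|_j+C_jh_j\|v\|_0 .
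$$
By induction, $\|H^nv\|_j\le2^{-n}(\|v\|_j+4C_jh_j\|v\|_0)$. So $I+H$ is inverted by its Neumann series in all these norms simultaneously.

By \eqref{sharp}, $\|(f_\xi)\|_j\le C_j(|f|_{j+3}+Z_{j+4}|f|_1)$. Therefore $v=(I+H)^{-1}(f_\xi)$ satisfies
$$
\|v\|_j\le C_j\big(|f|_{j+3}+Z_{j+6}|f|_3\big).
$$
By (T1) and (T2), $|E_\xi|_j\le C_j(|\xi|^j+|\xi|Z_{j+2})$. Hence the series $\sum v_\eta E_\eta$ converges in $C^\infty$, and its sum solves \eqref{moment}. Since $E_{-\xi}=\overline{E_\xi}$ and $f_{-\xi}=\overline{f_\xi}$, so does its real part, which we take as $\hat V$. Using \eqref{sharp} once more, we obtain
\begin{equation}\label{VR}
|\hat V|_j+|R|_j\le C_j\big(|f|_{j+3}+Z_{j+6}|f|_4\big).
\end{equation}

\smallskip
\emph{(e) Division.} Put $\chi=-R_0$ and $W_0=0$. For $\xi\neq0$ and $|\zeta|\le2$, put
$$W_\xi(\zeta)=\frac{R_\xi(\zeta)}{2\pi i\,(m+rk\zeta)}.$$
If $\xi\in\Lambda$, then $R_\xi(\zeta_\xi)=0$, and so
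$$
W_\xi(\zeta)=\frac1{2\pi i\,rk}\int_0^1R_\xi'\big(\zeta_\xi+s(\zeta-\zeta_\xi)\big)\,ds .
$$
If $\xi\notin\Lambda$, then $|m+rk\zeta|\ge|m|/3\ge\max(\frac13,r|k|)$, so the $l$-th derivative of $(m+rk\zeta)^{-1}$ is bounded by $3\,l!$. In both cases
$$|\partial_\zeta^lW_\xi|\le C_j\,r^{-1}|\xi|^{-(j-l)-3}\,|R|_{j+4}\qquad(l\le j).$$
Thus $W$ is smooth and real, it solves \eqref{cohom}, and $|W|_j+|\chi|_j\le C_jr^{-1}|R|_{j+4}$. Together with \eqref{VR} and (T2), this gives
$$|\hat z|_j\le C_j\,r^{-1}\big(|f|_{j+7}+Z_{j+10}|f|_8\big),$$
which implies \eqref{tame}.
\end{proof}

\subsection{The iteration}\label{s4}

Fix an integer $N\ge260$. Let $z_0$ consist of $V_0$ and of the formal solution of Lemma \ref{formal} for $V_0$, truncated after the order $\e^N$. Each norm $|z_0|_j$ is bounded uniformly in $r$, and $|\Phi(z_0)|_0\le Cr^{N+1}$. Put
$$M=1+\sup_r|z_0|_{12},\qquad\lambda_0=1/r,\qquad\lambda_{n+1}=\lambda_n^{3/2}.$$
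Given $z_n$, let $e_n=\Phi(z_n)$. Let $\hat z_n$ be given by Lemma \ref{inverse} with $z=z_n$ and $f=-e_n$, and set
$$z_{n+1}=z_n+\mathcal S_{\lambda_n}\hat z_n,$$
where each component is smoothed in its own variables. We show by induction that, for small $r$,
\begin{equation}\label{induction}
|z_n|_{12}\le M,\qquad|e_n|_0\le\lambda_n^{-N}.
\end{equation}
This holds for $n=0$. Assume that it holds up to $n$. The constants below depend on $V_0$, $N$ and $j$, but not on $n$ or $r$.

\smallskip
\emph{High norms.} For $i\le n$, (T1) gives $|e_i|_j\le C_j(1+|z_i|_{j+1})$. Since $r^{-1}\le\lambda_i$, \eqref{tame} then gives $|\hat z_i|_j\le C_j\lambda_i(1+|z_i|_{j+12})$. By (T4), for $j\ge12$,
$$1+|z_{i+1}|_j\le C_j\lambda_i^{13}(1+|z_i|_j).$$
Now $\prod_{i<n}\lambda_i\le\lambda_n^2$. Also $C_j^{\,n}\le C_j'\lambda_n$, because $\lambda_n\ge2^{(3/2)^n}$. Hence, for every $j$,
\begin{equation}\label{high}
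|z_n|_j+|e_n|_j\le C_j\lambda_n^{27},\qquad|\hat z_n|_j\le C_j\lambda_n^{28}.
\end{equation}
The exponents here do not depend on $j$. Interpolating between $|e_n|_0$ and $|e_n|_{8j}$, and using \eqref{tame} again, we find
\begin{equation}\label{interp}
|e_n|_j\le C_j\lambda_n^{4}|e_n|_0^{7/8},\qquad|\hat z_n|_j\le C_j\lambda_n^{32}|e_n|_0^{7/8}.
\end{equation}

\smallskip
\emph{The new error.} By \eqref{quad} and \eqref{approx},
$$
|e_{n+1}|_0\le C\big(|e_n|_1|\hat z_n|_1+|\hat z_n|_1^2+|\hat z_n-\mathcal S_{\lambda_n}\hat z_n|_1\big).
$$
We bound the first two terms by \eqref{interp}. For the third we use (T4) and \eqref{high} with $j=2N+29$. Since $N\ge260$, this gives
$$
|e_{n+1}|_0\le C\lambda_n^{64-7N/4}+C\lambda_n^{-2N}\le C\lambda_n^{-1}\lambda_{n+1}^{-N},
$$
which is at most $\lambda_{n+1}^{-N}$ for small $r$.

\smallskip
\emph{Convergence.} By (T4) and \eqref{interp}, applied at each step $i\le n$,
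$$|z_{i+1}-z_i|_j\le C_j\lambda_i^{32-7N/8}\le C_j\lambda_i^{-N/2}.$$
Summing, $|z_{n+1}-z_0|_j\le C_jr^{N/2}$. For $j=12$ and small $r$, this completes the proof of \eqref{induction}. The same bounds show that $z_n$ converges in $C^\infty$ to some $z=(w,\kappa,V)$ with
\begin{equation}\label{limit}
\Phi(z)=0,\qquad|z-z_0|_j\le C_jr^{N/2}\quad\text{for all }j .
\end{equation}

\subsection{End of the proof of Theorem \ref{main}}\label{s5}

Take $N>2K$. For small $r$, \eqref{limit} gives $\|V-V_0\|_{C^j}\le r^K$. For $0<|\e|\le r$ the function \eqref{ansatz} solves \eqref{HJ}, so the graph $\Gamma_\e$ of $P=\e^{-1}+\e Q$ is invariant.

Both $Q$ and $\partial_\sigma(\sigma Q)$ are bounded uniformly in $r$. Hence, for small $r$,
$$\partial_\e P=-\e^{-2}+\partial_\sigma(\sigma Q)<0,\qquad|P(x,t,\pm r)|\le2/r,$$
and $P\to\pm\infty$ as $\e\to0^\pm$. So the graphs $\Gamma_\e$ smoothly foliate a region containing $\{|p|\ge2/r\}$.

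On $\Gamma_\e$ we have $\dot x=g/\e$. By \eqref{angle}, $t+\vartheta-\nu x$ is constant along the orbits on $\Gamma_\e$. Therefore $\theta=x-\vartheta/\nu$ satisfies
\begin{equation}\label{omega}
\dot\theta=\omega:=1/\nu(\e).
\end{equation}
Since $\vartheta/\nu=O(r^2)$ in $C^1(\T^2)$, the map $(x,t)\mapsto(\theta,t)$ is a diffeomorphism. It conjugates the flow on $\Gamma_\e$ to a linear flow. \qed

\subsection{Proofs of Theorem \ref{analytic} and Corollary \ref{benney}}\label{s6}

Let $(w,\kappa,V)$ be the solution \eqref{limit}, with $r$ now fixed. The equation $\Phi=0$ at $\e=0$ shows that $\int_0^1V\,dx$ is a constant $v_0$. The function $S+v_0t$ solves \eqref{HJ} for $\tilde V=V-v_0$, and it has the form \eqref{ansatz} with the new parameter $\e(1-2v_0\e^2)^{-1/2}$. Adding a function of $t$ to the potential only lowers $\beta$ by its average. So we may assume that $V=\tilde V$.

\smallskip
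\emph{Holomorphic extension in $\e$.} Consider the complex Sobolev spaces
$$\mathcal X=(H^3(\T^2)/\C)\times\C,\qquad\mathcal Y=H^2(\T^2).$$
Since $\mathcal Y$ is an algebra, \eqref{Phi} defines a polynomial map $(\e,Y)\mapsto\Phi_\e(Y)$ from $\C\times\mathcal X$ to $\mathcal Y$, where $Y=(w,\kappa)$. Let $Y(a)$ be our solution for real $\e=a$. For small $\e=a+ib$, put
$$
Y^\circ(\e)=\sum_{l=0}^3\frac{(ib)^l}{l!}\,Y^{(l)}(a).
$$
Since $\Phi_a(Y(a))\equiv0$, we have $\|\Phi_\e(Y^\circ(\e))\|\le Cb^4$.

Let $g^\circ$ be the function $g$ associated with $Y^\circ(\e)$. The derivative of $\Phi_\e$ at $Y^\circ(\e)$, divided by $g^\circ$, is
$$(\hat w,\hat\kappa)\mapsto\hat w_x+(\e/g^\circ)\,\hat w_t-\hat\kappa .$$
Here $\e/g^\circ=a/g(\cdot,a)+ib\,(1+O(|\e|))$ in $C^2(\T^2)$. Use the real coordinates $(x,y)$ of \S\ref{s2} at the parameter value $a$. By \eqref{straight}, the operator becomes
$$
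W_x+(\nu(a)+ib)\,W_y-\hat\kappa+b\,\gamma\,W_y,\qquad\|\gamma\|_{C^2}=O(|\e|).
$$
For $b\ne0$ we have $|m+(\nu+ib)k|\ge|b||k|$. So the constant-coefficient part is an isomorphism $\mathcal X\to\mathcal Y$, whose inverse has norm at most $C/|b|$. The last term has norm $O(|b||\e|)$. For small $|\e|$, the whole derivative therefore has an inverse of norm at most $C/|b|$.

The remainder in \eqref{quad} is quadratic. By the contraction principle, for small $|\e|$ and $b\neq0$, the map $\Phi_\e$ has a unique zero $Y^*(\e)$ within distance $b^2$ of $Y^\circ(\e)$. This zero satisfies $\|Y^*-Y^\circ\|\le C|b|^3$, and the derivative of $\Phi_\e$ there is invertible. By uniqueness and the holomorphic implicit function theorem, $Y^*$ is holomorphic for $b\neq0$. It extends continuously to $b=0$ by $Y(a)$. By Morera's theorem it is holomorphic in a disc around $\e=0$. In particular $\kappa$ is holomorphic there, and so is $Q$, with values in $C^0(\T^2)$.

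\smallskip
\emph{The first integral.} On $\Gamma_\e$ we have $1/p=\e/g=\e+V\e^3+O(\e^4)$. We can invert this relation on a disc that does not depend on $(x,t)$. This expresses $\e$ as a function that is holomorphic in $1/p$, and smooth in $(x,t,1/p)$ for real $p$. The function $F=1/\e$ is then a first integral, and it has the stated expansion with $A_0=V$.

\smallskip
\emph{The $\beta$-function.} In \eqref{ansatz} we have $c=\e^{-1}-\e\kappa$ and $E=1/(2\e^2)$. So \eqref{betaS} and \eqref{omega} give
$$
\beta(\omega)-\frac{\omega^2}2=-\frac12\Big(\frac1\e-\frac1\nu\Big)^2-\frac\e\nu\,\kappa,\qquad\nu=\frac1\omega .
$$
By Lemma \ref{formal}, the Taylor series of $\kappa$ is \eqref{kappa}, and hence $\nu=\e+O(\e^5)$. The right-hand side is therefore a holomorphic function of $1/\omega$ near $0$, equal to $-\kappa(1/\omega)+O(\omega^{-6})$. This proves Theorem \ref{analytic}.

Finally, expand $F_t+pF_x-\partial_xA_0\,F_p=0$ in powers of $1/p$. The coefficient of $p^{-n-1}$ is the $n$-th equation of Benney's chain, and Cauchy's estimates give $|A_n|\le C^{n+1}$. Together with Theorem \ref{main}, this proves Corollary \ref{benney}. \qed

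\section{Some examples}\label{examples}

\subsection{Travelling waves}

These provide a check of the coefficients in Theorem \ref{analytic}. Let $V=v(x)$ with $\av v=0$. The tori are energy levels, and $1+\e^2Q=\sqrt{1-2\e^2v}$. Averaging gives
$$
\kappa=\tfrac12\av{v^2}\,\e^2+\tfrac12\av{v^3}\,\e^4+O(\e^6).
$$
For $V=v(mx+kt)$, pass to the frame moving with speed $u=-k/m$. We obtain
$$
\beta(\omega)=\frac{\omega^2}2-\frac{\av{v^2}}{2(\omega-u)^2}-\frac{\av{v^3}}{2(\omega-u)^4}+O(\omega^{-6}).
$$
On the other hand $U=-uV$, so that
$$\I_2=\av{v^2},\qquad\I_3=-u\av{v^2},\qquad\I_4=3u^2\av{v^2}+\av{v^3}.$$
Expanding the previous formula in powers of $1/\omega$ gives $\beta_2=-\frac12\I_2$, $\beta_3=\I_3$ and $\beta_4=-\frac12\I_4$, as predicted.

\subsection{A forced pendulum}

Let
$$V_0=\frac1{4\pi^2}(1+\delta\cos2\pi t)\cos2\pi x,\qquad\delta\neq0 .$$
Its Fourier coefficients at $(1,0)$ and $(1,1)$ are nonzero, and the same is true for every potential close to it. For a potential of the form \eqref{wave}, all the modes with nonzero frequency in $x$ are collinear. So the potentials that Theorem \ref{main} produces near $V_0$ are not travelling waves, which answers Bialy's question.

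These potentials can even be chaotic at bounded velocities. With $q=2\pi x$, the equation for $V_0$ is $\ddot q=(1+\delta\cos2\pi t)\sin q$. For $\delta=0$ it has the homoclinic orbit $q=4\arctan e^s$, along which $1-\cos q=2/\cosh^2s$. Up to a constant factor, the Melnikov potential is
$$
\int_\R\frac{2\cos2\pi(s+t_0)}{\cosh^2s}\,ds=\frac{4\pi^2}{\sinh\pi^2}\,\cos2\pi t_0 ,
$$
and its critical points are nondegenerate. By the Poincar\'e--Melnikov criterion \cite[\S4.5]{GH}, for small $\delta\neq0$ the hyperbolic periodic orbit $q=0$ has a transverse homoclinic orbit. This orbit persists under $C^2$-small changes of the potential. Theorems \ref{main} and \ref{analytic} therefore give the following.

\begin{Cor}
There are smooth periodic potentials whose Newton equation has positive topological entropy and is totally integrable at infinity, with a first integral that is analytic in $p$ for large $|p|$.
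\end{Cor}

\end{document}
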